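# First-order sentences in random groups: a proof by rescaling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a new proof that, at every density $d<1/2$, a random group almost surely satisfies a given first-order sentence precisely when a non-abelian free group does. The proof is a back-and-forth argument on a real tree and uses no quantifier elimination.

## 1 Introduction

Let $F=F_n$ be free on $e_1,\dots,e_n$, with $n\ge2$. A random group $\Gamma$ of density $d$ is the quotient of $F$ by $\lfloor(2n-1)^{d\ell}\rfloor$ reduced words of length $\ell$, chosen uniformly and independently. A property holds *almost surely* if its probability tends to $1$ as $\ell\to\infty$.

Kharlampovich and Sklinos showed that for $d<1/16$ the groups $\Gamma$ and $F$ agree on universal sentences [KS1] and on $\forall\exists$-sentences [KS2]. Massalha treated universal sentences [Ma1] and sentences of minimal rank [Ma2] for all $d<1/2$. Kharlampovich, Miasnikov and Sklinos [KMS] obtained the result for arbitrary sentences by running the quantifier elimination of [Se2, KM] in both groups at once. That requires Makanin–Razborov diagrams, towers, formal solutions and the termination of the sieve procedure.

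We reprove the two theorems of [KMS] without any of these results.

**Theorem 1.** *Let $0\le d<1/2$. A first-order sentence, possibly with constants from $F$, holds almost surely in $\Gamma$ if and only if it holds in $F$.*

Applying this to $\forall p\,(\phi\leftrightarrow\psi)$ gives the second.

**Theorem 2.** *Two formulas are equivalent in $F$ if and only if they are almost surely equivalent in $\Gamma$. In particular, this holds when one of them is a boolean combination of $\exists\forall$-formulas.*

The idea is as follows. Take $\ell$ infinite, in a nonstandard model. For $\lambda\gg\ell$, the elements of length $O(\lambda)$ act on a real tree. We show that any of them can be shrunk by half without changing its type, in this subgroup, over the elements of length $\ll\lambda$. So a shortest witness of a formula is never much longer than the parameters, and the elements of length $O(\ell)$ form an elementary subgroup (Section 3). At scale $\ell$ each element involves only finitely many relators, and these can be avoided one at a time (Section 4).

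We use five published results, stated in Section 2.1. Three of them belong to Rips's theory of real trees.

Several ideas are borrowed. Subgroups defined by length bounds in an ultrapower are studied by Debruille [De], following Ould Houcine. For a fixed torsion-free hyperbolic group, [De] proves that they are elementary for positive formulas. Choosing a shortest witness imitates the shortening argument [RS], which also contains the model for Lemma 1. The growth argument in Lemma 4 comes from [GLP], and Lemma 6 is a version of Merzlyakov's generic words [Me]. Section 4 combines Gromov's counting [Gr] with a closure operation modelled on Shelah–Spencer [SS]. It recovers the lifting theorem of [KS1, Ma1] for solutions of length $O(\ell)$.

## 2 Preliminary results

### 2.1 Quoted results

We follow [Gu, §1]. An *arc* in a real tree is a non-degenerate segment, and two subtrees *overlap* if they share an arc. A subtree is *transverse* if it equals each of its translates that it overlaps. A *transverse covering* is an invariant family of pairwise non-overlapping closed subtrees, called *pieces*, such that each arc is covered by finitely many of them. A *junction* is a point lying in two pieces.

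A subtree $Y$ is *indecomposable* if, for all arcs $I,J\subset Y$, the arc $J$ is covered by a finite chain of translates of $I$, each overlapping the next. Such a subtree lies in every transverse subtree that it overlaps. Indecomposable actions are minimal, and morphisms of trees preserve indecomposability. The tree dual to an *arational* (minimal and filling) measured lamination on a compact hyperbolic surface is indecomposable.

**Theorem A** ([Gr, Ol1, Ol2]). *For $d<1/2$ there is $M$ such that almost surely $\Gamma$ is torsion-free and $M\ell$-hyperbolic, and every trivial word of length $m$ bounds a van Kampen diagram with at most $Mm/\ell$ faces.*

**Theorem B** ([LP, Theorem 3.7], [Gu, §1, Proposition 1.25]). *Let a group generated by a finite set $E$ act minimally on a real tree with base point $o$. Then it is a quotient of a finitely generated group $L$, with lifts $\tilde x\in L$ of the $x\in E$, such that:*

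1. *$\tilde x\tilde y=\tilde z$ whenever $xy=z$ in $E$;*
2. *there is an equivariant morphism $\varphi$ from a pointed $L$-tree $(\hat T,\hat o)$ to the given pointed tree, isometric on each $[\hat o,\tilde x\hat o]$;*
3. *$\hat T$ has a transverse covering by indecomposable subtrees and by arcs without interior branch points;*
4. *there are finitely many orbits of pieces, and the stabilizer of a piece has finitely many orbits of junctions and is finitely generated relative to their stabilizers.*

**Theorem C** ([Se1], [Gu, Proposition 4.3]). *Let a torsion-free group act minimally and non-trivially on a real tree, with trivial arc stabilizers. Suppose it is finitely generated and freely indecomposable relative to finitely many elliptic subgroups. Then the tree has a transverse covering in which the action on each piece is either an action on a line with dense orbits or dual to an arational lamination.*

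**Theorem D** ([Ho, Theorem 5.3]). *Let a countable group $Q=Q_1*\dots*Q_k*F_r$ act minimally on a real tree $Y$, with trivial arc stabilizers and each $Q_i$ elliptic. Then $Y$ is a limit, in the equivariant Gromov topology, of minimal simplicial $Q$-trees that have trivial edge stabilizers, have each $Q_i$ elliptic, and admit $1$-Lipschitz equivariant maps to $Y$.*

**Theorem E** ([LM, Theorem 1.2], [EGPS, Theorem 1.4]). *On a hyperbolic surface, orientable or not, the closure of the mapping class group orbit of an arational measured lamination $\mathcal F$ contains $c\mathcal F$ for every $c>0$.*

### 2.2 Scales

We work in a $(2^{\aleph_0})^+$-saturated nonstandard universe. The words "finite" and "generated" keep their ordinary meaning. We write $a=O(b)$ if $a/b$ is finite, and $a\ll b$ if it is infinitesimal.

Let $G$ be an internal torsion-free $\delta$-hyperbolic group with word length $\operatorname{len}$, where $\delta\ge1$ may be infinite. The centralizer $C(g)$ of a non-trivial element is internally cyclic and malnormal. Put $G_\mu=\{g:\operatorname{len}g=O(\mu)\}$.

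**Definition 1.** The group $G$ is *admissible* if $G_\delta\equiv F$ and for each standard $M$ there is a standard $M'$ with the following property.

$(*)$ Let $x_1,x_2,w\in G_\delta$ with $x_1\ne1$, and suppose that the $x_i$ and $w^{-1}x_iw$ have length at most $M\delta$. Then $C(x_1)w$ contains an element of length at most $M'\delta$. If $\operatorname{len}w>M'\delta$, then $x_1$ and $x_2$ commute.

In a free group, $(*)$ holds with $\delta=1$ and $M'=3M$, as one sees from the axes of the $x_i$. So ${}^*F$ is admissible.

Let $G$ be admissible and $\lambda\gg\delta$. Put
$$H=G_\lambda,\qquad K=\{g:\operatorname{len}g\ll\lambda\},\qquad |g|=\operatorname{st}(\operatorname{len}g/\lambda).$$
Then $T=H/K$, with distance $|x^{-1}y|$, is a real tree with base point $o=K$. The group $H$ acts on it transitively. We write $[x]$ for the segment $[o,xo]$.

An upper bound on $|x|$, or on the overlap of all translates of one segment with another, is a countable conjunction of internal conditions. By saturation, to satisfy continuum many such conditions it suffices to satisfy any finitely many with arbitrarily small error.

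**Lemma 1.**

1. *Elements of $H$ that fix a common arc commute.*
2. *For $1\ne k\in K$, the fixed set of $k$ is a line $\Lambda_k$. The group $C_H(k)$ acts on it transitively by translations, and $C_H(k)=C_K(k)\times\mathbb R$. We call translates of these lines, and arcs in them,* periodic.
3. *If elements of $H$ shift an arc along itself by arbitrarily small positive amounts, then the arc is periodic.*
4. *There are uncountably many orbits of periodic lines.*

*Proof.* We use a standard fact. An isometry that moves both ends of a geodesic by at most $\mu$ shifts it along itself, up to an error $O(\delta)$, outside an $O(\mu+\delta)$-neighbourhood of the ends.

1. Let $g,h$ fix an arc. Then $u=[g,h]$, $gug^{-1}$ and $huh^{-1}$ move the points of a long geodesic by $O(\delta)$, so they commute by $(*)$. If $u\ne1$, malnormality gives $g,h\in C(u)$, which is absurd.

2. Let $z$ generate $C(k)$, and let $\Omega$ be the $C(k)$-orbit of a vertex on a geodesic joining the fixed points of $z$ at infinity. The stable length of $z$ is positive and $\ll\lambda$.

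   Suppose that $k$ moves $w$ by $\ll\lambda$ but the distance from $w$ to $\Omega$ is not $\ll\lambda$. Since $k$ preserves the distance to $\Omega$, it moves the middle of a shortest path from $\Omega$ to $w$ by $O(\delta)$. Take vertices $w_1,w_2$ there, in this order, at a distance that is $O(\delta)$ but exceeds $M'\delta$. By $(*)$, the orbit $C(k)w_2$ passes within $M'\delta$ of $w_1$. This contradicts the choice of a shortest path.

   So the fixed set of $k$ is the image of $\Omega\cap H$, which is a line. The $z^m\in H$ with $m$ divisible by all standard integers form a $\mathbb Q$-vector space, which still acts transitively on this line. This gives the splitting.

3. As in 1, the elements with small shift commute. So they are internal powers of one element $z$, whose stable length is $\ll\lambda$. Then $z$ fixes their common axis, which contains the arc.

4. Suppose non-trivial $x,y\in G_\delta$ have conjugate centralizers. A shortest conjugator lies in $G_\delta$, since otherwise part 2, at the scale of its length, would shorten it. As $G_\delta\equiv F$, there are arbitrarily many elements of $G_\delta$ with pairwise non-conjugate centralizers in $G$. Saturation gives uncountably many in $K$. $\square$

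It follows that $\Lambda_k$ is transverse, with stabilizer $C_H(k)$. It also follows that a non-periodic arc has trivial setwise stabilizer, since an elliptic element and its square have the same fixed set.

## 3 Shrinking an element without changing its type

Throughout this section $G$ is admissible and $\lambda\gg\delta$.

### 3.1 Homotheties

A factorization $z=xy$ is *geodesic* if $|z|=|x|+|y|$, and then $x$ is a *prefix* of $z$. A symmetric set $P$ with $K\subset P\subset H$ is *hereditary* if it contains both factors of every geodesic factorization of its elements.

A hereditary subgroup $A$ is called *convex*. Then $T_A=Ao$ is a subtree, and every element carrying a point of $T_A$ into $T_A$ lies in $A$. An *$A$-arc* is an arc $[xo,yo]$ with $x^{-1}y\in A$. An arc covered by finitely many $A$-arcs is an $A$-arc.

Let $\operatorname{cv}(W)$ be the least convex subgroup containing $W$. We call it *small* if $W$ is countable.

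**Definition 2.** Let $c>0$. A *$c$-homothety* on a hereditary set $P$ is an injection $f:P\to H$ that fixes $K$ pointwise, commutes with inversion, multiplies lengths by $c$, and satisfies $f(xy)=f(x)f(y)$ for geodesic factorizations of elements of $P$.

**Lemma 2.** *The group $\langle P\rangle$ is convex, and $f$ extends to an isomorphism of $\langle P\rangle$ onto a convex subgroup that multiplies lengths by $c$.*

*Proof.* For any $x,y$ there are geodesic factorizations $x=x'u$, $y=u^{-1}y'$ and $xy=x'y'$. Hence $\langle P\rangle$ consists of the geodesic products of elements of $P$. Define $f$ on such a product factor by factor. Two geodesic factorizations have a common refinement, so this is well defined. The factorizations above show that it is a homomorphism.

For $x\in P$, each prefix of $f(x)$ is the image of a prefix of $x$. By injectivity on $P$, cancellation between $f(x)$ and $f(y)$ would force cancellation between $x$ and $y$. So geodesic products stay geodesic. The statements about lengths, injectivity and the image follow. $\square$

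The union of two $c$-homotheties is again one, provided that their domains meet only in $K$ and so do their images.

### 3.2 Lines and surfaces

A *surface subgroup* $S\le H$ is the fundamental group of a compact hyperbolic surface whose minimal subtree $Y_S$ is dual to an arational lamination. Its non-trivial point stabilizers in $Y_S$ are the boundary subgroups. It is *maximal* if $gY_S$ overlaps $Y_S$ only for $g\in S$.

**Definition 3.** A *block* is a periodic line or the tree of a maximal surface subgroup. Let $N$ be the convex subgroup generated by all $x^{-1}y$ with $xo$ and $yo$ in a common block.

Blocks are indecomposable and transverse. So distinct blocks do not overlap, and a segment overlaps only countably many. If a block contains an $A$-arc, then all its arcs are $A$-arcs. For small $A$, this happens for only countably many orbits of blocks.

**Lemma 3.** *Let $f:A\to A'$ be a $c$-homothety between small convex subgroups, and let $Y$ be a block. Then $f$ extends to a $c$-homothety $A_1\to A_1'$ of small convex subgroups such that $Y$ contains an $A_1$-arc and $A_1'\le\langle A',N\rangle$.*

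*Proof.* We may assume that $Y$ contains $o$ and contains no $A$-arc. Let $S$ be its stabilizer. It suffices to find:

- a block $Y'$ containing no $A'$-arc, and an isomorphism $h$ from $S$ to its stabilizer;
- an equivariant bijection $p\mapsto p'$ from $Y$ to $Y'$ that multiplies distances by $c$;
- for each $p\in Y$, an element $e_p$ with $e_pp=p'$ that induces $h$ on $S_p$ by conjugation.

Indeed, choose a point $p=x_po$ in each $S$-orbit, and put $(sx_pk)'=h(s)e_px_pk$ for $s\in S$, $k\in K$. This is a bijection from $\{x:xo\in Y\}$ to $\{x:xo\in Y'\}$. By transversality, $x^{-1}y\mapsto x'^{-1}y'$ is well defined and injective. It is a $c$-homothety, and Lemma 2 applies to its union with $f$.

*Lines.* If $Y=\Lambda_k$, take $Y'=Y$ and $h=\mathrm{id}\times c$ on $C_K(k)\times\mathbb R$, with $e_p\in C_H(k)$. A periodic line through $o$, say $\Lambda_k$, contains an $A$-arc exactly when $x^{-1}kx\in K$ for some $x\in A\setminus K$. Since $f$ preserves this condition, $Y$ contains no $A'$-arc.

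*Surfaces.* Let $(Y,o)$ be dual to a lamination $\mathcal F$ with base point $\tilde o\in\mathbb H^2$. By Theorem E, choose mapping classes $\tau_i$ with $\tau_i\mathcal F\to c\mathcal F$.

We may assume that they preserve each oriented boundary curve. The classes that do so form a normal subgroup of finite index $m$, so we can approximate $c^{1/m}\mathcal F$ within one coset and take $m$-fold products. By perturbing $c$, we may also assume that a fixed non-peripheral element $s_0\ne1$ has pairwise distinct lengths for the laminations $\tau_i\mathcal F$.

Composing with conjugations in $H$ gives embeddings $h_i:S\to H$ onto maximal surface subgroups, whose pointed trees are dual to $(\tau_i\mathcal F,\tilde o)$. Thus $|h_i(s)|\to c|s|$, and the $h_i(s_0)$ are pairwise non-conjugate. Each boundary element $b$ is conjugate to $h_i(b)$, and by Lemma 1(2) the conjugators can be taken of bounded length.

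We claim that for $x,y\in S$ and $\varepsilon>0$ there is a finite set $\Phi\subset S$ such that, for large $i$, the segments $[h_ix]$ and $g[h_iy]$ overlap in length greater than $\varepsilon$ only when $g\in h_i(\Phi)$. Otherwise, along a subsequence, there are distinct $s_i\in S$ such that the geodesics crossing both $[\tilde o,x\tilde o]$ and $s_i[\tilde o,y\tilde o]$ have $\tau_i\mathcal F$-measure greater than $\varepsilon$. We may assume $s_i\tilde o\to\xi\in\partial\mathbb H^2$. In the limit, the compact set of geodesics that meet $[\tilde o,x\tilde o]$ and end at $\xi$ has positive $\mathcal F$-measure. This is impossible, because $\mathcal F$ has no atoms and at most countably many leaves end at $\xi$.

Saturation now gives a homomorphism $h:S\to H$ with $|h(s)|=c|s|$ that satisfies the claim and preserves the conjugacy classes of boundary elements. We can also require $h(s_0)$ to avoid any countably many conjugacy classes. The convex hull $Y'$ of $h(S)o$ is then a $c$-homothetic copy of $Y$, and it is a block by the claim. Only countably many conjugacy classes meet the stabilizers of surface blocks that contain $A'$-arcs, so we can arrange that $Y'$ contains no $A'$-arc. Finally, by Lemma 1(2), a conjugator from a boundary element to its image can be adjusted to carry $p$ to $p'$. $\square$

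### 3.3 Outside the blocks the group is locally free

**Lemma 4.** *Let a countable group $Q_0\le H$ act indecomposably on a subtree $Y_0$ that overlaps no block. Suppose $Q_0$ is finitely generated relative to the stabilizers of $p_1,\dots,p_r\in Y_0$. Then there is a countable group $Q$ with $Q_0\le Q\le H$ such that:*

1. *$Y=QY_0$ is its minimal subtree, is not a line, and has trivial arc stabilizers;*
2. *$Q$ is a free product of finitely many elliptic subgroups and a free group of finite rank, and each non-trivial stabilizer $Q_{p_i}$ is conjugate into an elliptic factor.*

*Proof.* Consider the groups $Q$ generated by $Q_0$ and finitely many elements $g$ for which $gY_0$ overlaps $Y_0$. For each of them, $Y=QY_0$ is the minimal subtree and contains no periodic arc. So its arc stabilizers are trivial, and by Lemma 1(3) no subgroup acts on a line of $Y$ with dense orbits. This gives 1. We show that if 2 fails, then $Q$ is a surface subgroup.

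If 2 fails, the Grushko decomposition of $Q$ relative to the $Q_{p_i}$ has a non-elliptic, relatively freely indecomposable factor $Q_1$. By Theorem C, $Q_1$ contains a surface subgroup $S$ such that $Y_S$ is transverse for $Q_1$, with stabilizer $S$.

Suppose that some $g\in Q\setminus Q_1$ maps an arc $I\subset Y_S$ into $Y_S$. Since $Q$ is torsion-free and $Q_1$ is a free factor, $\langle Q_1,g\rangle=Q_1*\langle g\rangle$. Cover $gI$ by finitely many $S$-translates of each of two disjoint subarcs of $I$. This gives a finite set $\Phi\subset S$ such that, for each $q\in I$, at least two $s\in\Phi$ satisfy $sgq\in I$. Start from a point of $I$ with trivial stabilizer in $Q$. Words $s_mg\cdots s_1g$ then reach $2^m$ distinct points of $I$. But each step is the restriction of one of finitely many isometries of $\mathbb R\supset I$, and these generate a group of polynomial growth. This is a contradiction.

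Hence $Y_S$ is transverse for $Q$, with stabilizer $S$. After conjugation it overlaps $Y_0$, so it contains $Y_0$. All the generators of $Q$ then preserve $Y_S$, and $Q=S$.

Now suppose that all these groups $Q$, including $Q_0$, are surface subgroups. The boundary elements of $Q_0$ are elliptic, so they are peripheral in $Q$. If $Q_0$ had infinite index, the corresponding covering surface would be non-compact, and $Q_0$ would split freely relative to its boundary. A surface group does not. So the index is finite, and it is at most $|\chi(Q_0)|$. Choose $Q$ for which it is largest. Its tree is $Y_0$, and it contains every $g$ for which $gY_0$ overlaps $Y_0$. Thus $Y_0$ is a block, contrary to the hypothesis. $\square$

Given a convex subgroup $A$ and $t_1,\dots,t_k\in H\setminus K$, put
$$\hat A=A*\langle\hat t_1\rangle*\dots*\langle\hat t_k\rangle .$$
Let $\nu:\hat A\to H$ fix $A$ and send $\hat t_i$ to $t_i$. For a reduced word $w$ in elements of $A$ and letters $\hat t_i^{\pm1}$, let $\|w\|$ be the sum of the lengths of the images of its letters. Thus $|\nu(w)|\le\|w\|$.

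**Lemma 5.** *Let $E\subset H$ be finite and let $\varepsilon>0$. Suppose that every block overlapping some $[x]$, $x\in E$, contains an $A$-arc. Then there are $t_1,\dots,t_k$ and lifts $\hat x\in\hat A$ of the $x\in E$ such that:*

- *$\hat x\hat y=\hat z$ whenever $xy=z$ in $E$;*
- *$\hat x=x$ for $x\in E\cap A$;*
- *$\|\hat x\|\le|x|+\varepsilon$.*

*Proof.* We may assume $E\not\subset K$. The stabilizer of a direction at $o$ is abelian and $K$ is not. So, after adding an element of $K$ to $E$, we may assume that $o$ lies on the axis of an element of $\langle E\rangle$. The minimal subtree of $\langle E\rangle$ is then the union of the translates of the segments $[x]$, $x\in E$. Apply Theorem B to it. *Mark* the junctions of $\hat T$ and the orbit of $\hat o$, and subdivide the arc pieces at marked points.

A *frame* is a pair $(v,x)$, where $v$ is a marked point, $x\in H$ and $xo=\varphi(v)$. A *labelling* is an invariant function $\sigma$ from pairs of frames to $\hat A$ such that:

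- $\sigma(\alpha,\beta)\sigma(\beta,\gamma)=\sigma(\alpha,\gamma)$;
- $\sigma((v,x),(w,y))$ is a lift of $x^{-1}y$, and is the element $x^{-1}y\in K$ when $v=w$.

We label one piece in each orbit, invariantly under its stabilizer. There are three cases.

(i) *The piece is an arc whose endpoints have frames with $x^{-1}y\in A$, or it is indecomposable and its image contains an $A$-arc.* Then $x^{-1}y\in A$ for all frames of the piece. Put $\sigma=x^{-1}y$.

(ii) *The piece is any other arc $[v,w]$.* Choose frames $(v,x)$ and $(w,y)$, and introduce a new letter $\hat t$ with $t=x^{-1}y$. Put $\sigma((v,xk),(w,yk'))=k^{-1}\hat tk'$. The arc $[xo,yo]$ is not an $A$-arc, so it is not periodic. Hence the stabilizer of the piece has trivial image in $H$, and $\sigma$ is invariant.

(iii) *The piece is indecomposable and its image $Y_0$ contains no $A$-arc.* Then $Y_0$ overlaps no block. Apply Lemma 4 to the image $Q_0$ of the stabilizer and to the images of representatives of the marked points. Keep one point $p_i$ in each $Q$-orbit. Theorem D gives simplicial trees $Y_m\to Y$, with points $p_i^m\in Y_m$ such that
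$$\operatorname{dist}(p_i^m,gp_j^m)\to\operatorname{dist}(p_i,gp_j)\qquad(g\in Q).$$

We arrange that $p_i^m$ maps to $p_i$ and is fixed by $Q_{p_i}$. If $Q_{p_i}\ne1$, this group fixes a unique vertex of $Y_m$. That vertex maps to $p_i$ and its distance from $p_i^m$ tends to $0$, so we use it instead.

If $Q_{p_i}=1$, choose two elements of $Q$ whose axes lie in different components of $Y\setminus\{p_i\}$. For each $q\in Y$, one of them satisfies
$$\operatorname{dist}(q,gq)=\operatorname{dist}(p_i,gp_i)+2\operatorname{dist}(p_i,q).$$
Since the maps $Y_m\to Y$ are $1$-Lipschitz, the image of $p_i^m$ tends to $p_i$. Attach at $p_i^m$, equivariantly, a short edge whose other end maps to $p_i$, and use that end instead.

Now label the edges of $Y_m$ as in (i) and (ii), which is possible because they have trivial stabilizers. Multiply labels along paths, and pull the result back to the piece. For large $m$, any prescribed finitely many labels have norm at most $|x^{-1}y|$ plus an arbitrarily small error.

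Multiplying along the pieces crossed by a segment gives a labelling of $\hat T$. By the second condition on labellings, it does not depend on the frames chosen at junctions. Put $\hat x=\sigma((\hat o,1),(\tilde x\hat o,x))$. Invariance gives the relations. The bound on norms holds because $\varphi$ is isometric on $[\hat o,\tilde x\hat o]$. If $x\in A$, this segment crosses only pieces of type (i), so $\hat x=x$. $\square$

**Lemma 6.** *Let $A'$ be a small convex subgroup and let $l_1,\dots,l_k>0$. There are $t_1',\dots,t_k'\in H$ with $|t_i'|=l_i$ such that no $[t_i']$ contains an $A'$-arc, and $g[t_i']$ overlaps $[t_j']$ only if $i=j$ and $g=1$. The tuple can be chosen in any internal set that contains $N^k$.*

*Proof.* Fix $m$. By Lemma 1(4), there are $km$ periodic lines through $o$, in distinct orbits, that contain no $A'$-arcs. Take for $t_i'$ a product of $m$ translations of length $l_i/m$, using each line once. These products are geodesic and lie in $N$, and their segments contain no $A'$-arcs.

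An overlap of $g[t_i']$ with $[t_j']$ of length greater than $l_i/m$ involves two consecutive factors. It forces $i=j$, and it forces $g$ to preserve two distinct periodic lines, so $g=1$. Since $m$ is arbitrary, saturation finishes the proof. $\square$

### 3.4 Back-and-forth

**Proposition 1.** *Let $f:A\to A'$ be a $c$-homothety between small convex subgroups, and let $b\in H$. Then $f$ extends to a $c$-homothety on a small convex subgroup containing $b$. Given an internal set $X\supset\langle A',N\rangle$, we can arrange that $f(b)\in X$.*

*Proof.* Applying Lemma 3 countably many times, we may assume that every block overlapping $[b]$ contains an $A$-arc. This does not change $\langle A',N\rangle$. Put $B=\operatorname{cv}(A\cup\{b\})$. Every block overlapping $T_B$ then contains an $A$-arc.

Choose a subgroup $B_0\le B$, of cardinality at most $2^{\aleph_0}$, that contains $b$ and a countable set $W$ with $A=\operatorname{cv}(W)$. By closing off, we can require that for all $x,y\in B_0$:

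- $[x]\subset B_0o$;
- if $x\in KyK$, then $x=kyk'$ for some $k,k'\in K\cap B_0$.

The set $KB_0K$ is then hereditary and generates $B$. Define
$$\rho(x,y)=\inf\{|u|+|v|:x=uyv\}.$$
Then $\rho(x,1)=|x|$. By saturation, $\rho(x,y)=0$ if and only if $x\in KyK$.

*Step 1. There is a homomorphism $h:B_0\to H$ that equals $f$ on $A\cap B_0$, sends $b$ into $X$, and satisfies*
$$|h(x)|\le c|x|,\qquad\rho(h(x),h(y))\ge c\rho(x,y).$$

By saturation it suffices to treat a finite set $E\ni b$, with a small error in the first inequality. Take lifts $\hat x$ from Lemma 5, and take $t_i'$ of length $c|t_i|$ from Lemma 6. Let $h_0:\hat A\to H$ extend $f$ and send $\hat t_i$ to $t_i'$. The tuples $(t_i')$ for which $h_0(\hat b)\in X$ form an internal set containing $N^k$, so we may require this as well.

By Lemma 6, the images of the letters of a reduced word do not cancel. Hence $|h_0(w)|=c\|w\|$, and $h_0$ is injective. Put $h(x)=h_0(\hat x)$. It remains to check the inequality for $\rho$.

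Suppose $h(x)=u\,h(y)\,v$. If $[h(x)]$ and $u[h(y)]$ do not overlap, then
$$|u|+|v|\ge|h(x)|+|h(y)|\ge c|x|+c|y|\ge c\rho(x,y).$$
If they overlap, then either two $A'$-arcs overlap or two translates of the same $[t_i']$ do. In both cases $u=h_0(\hat u)$ for some $\hat u\in\hat A$, and hence $v=h_0(\hat v)$. Then $\hat x=\hat u\hat y\hat v$. Applying $\nu$ gives
$$|u|+|v|=c\|\hat u\|+c\|\hat v\|\ge c\rho(x,y).$$
This proves Step 1. Taking $y=1$ shows that $|h(x)|=c|x|$.

*Step 2. For $x,y\in B_0$ and $k,k'\in K$, we have $x=kyk'$ if and only if $h(x)=kh(y)k'$.*

Either equation gives $\rho(x,y)=0$. By the choice of $B_0$, we may therefore assume $x=y$. If $y\in A$, the statement holds because $f$ is an isomorphism fixing $K$.

Otherwise $[y]$ is not an $A$-arc, so it is not periodic. We show that $[h(y)]$ is not periodic either, so that both equations hold only for $k=k'=1$. Suppose it is periodic. For small $s>0$, take geodesic factorizations $y=y_1y_2=y_3y_4$ in $B_0$ with $|y_2|=|y_3|=s$. By Lemma 1(2), $h(y_1)\in Kh(y_4)K$. So $\rho(y_1,y_4)=0$, and some element shifts $[y]$ along itself by $s$. This contradicts Lemma 1(3).

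By Step 2, the map $kxk'\mapsto kh(x)k'$ is well defined and injective on $KB_0K$. It is a $c$-homothety, because every prefix of an element of $B_0$ lies in $B_0K$. Lemma 2 extends it to $B$. The extension agrees with $f$ on $K$ and on $A\cap B_0$, and these generate $A$. $\square$

The inverse of a $c$-homothety is a $c^{-1}$-homothety. So the $c$-homotheties between small convex subgroups form a back-and-forth system on $H$, and **each of them preserves the truth of all formulas in $H$**.

**Theorem 3.** *If $G$ is admissible, then $G_\mu\prec G$ for every $\mu\ge\delta$.*

*Proof.* We use induction on formulas, for all $\mu$ at once. Only the existential quantifier needs an argument.

Let $a$ be a tuple in $G_\mu$ with $G\models\exists y\,\phi(a,y)$. The set of witnesses is internal, so it has a shortest element $b$. Suppose that $\lambda=\operatorname{len}b\gg\mu$, and form $H$ and $K$ at this scale. Then $a$ lies in $K$, and $H\models\phi(a,b)$ by induction.

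By Proposition 1, the identity of $K$ extends to a $\frac12$-homothety $f$ defined at $b$. Then $H\models\phi(a,f(b))$, and $G\models\phi(a,f(b))$ by induction. But $f(b)$ is shorter than $b$. This contradiction shows that $b\in G_\mu$, and the induction hypothesis finishes the proof. $\square$

**Proposition 2.** *If $H\models\exists y\,\phi(a,y)$, then there is a witness in $\langle\operatorname{cv}(a),N\rangle$.*

*Proof.* Otherwise, since $H\prec G$, this subgroup lies in the internal set $X=\{y:G\models\neg\phi(a,y)\}$. Let $b\in H$ be a witness. Extend the identity of $\operatorname{cv}(a)$ to a $1$-homothety $f$ with $f(b)\in X$. Since $f$ preserves $\phi$, this is a contradiction. $\square$

## 4 Validation of a sentence in a random group

Suppose that a sentence true in $F$ is not almost surely true in $\Gamma$. By transfer and saturation, there are an infinite $\ell$ and an internal set of relators $R$ with two properties. The sentence fails in $G={}^*F/\langle\!\langle R\rangle\!\rangle$. The conclusions of Theorem A hold, and so does that of Lemma 9 in the appendix, for all standard values of its parameters. We will reach a contradiction.

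Let $\pi:{}^*F\to G$ be the quotient map, and let $\delta$ be the hyperbolicity constant $M\ell$ of Theorem A. In this section **$H,K,T,N$ refer to the free group ${}^*F$ at scale $\ell$**. Thus $\pi(H)=G_\delta$, and $|r|=1$ for $r\in R$. By Theorem A, the kernel of $\pi|_H$ is the normal closure of $R$ in $H$.

### 4.1 Avoiding a relator

Let $p$ be an interior point of $[r]$, where $r\in R$. An *occurrence* of $p$ in $x\in H$ is an element $g\in H$ that maps a neighbourhood of $p$ in $[r]$ into $[x]$. It *lands* at $gp$.

Let $\mathcal R\subset R$ and $W\subset H$ be finite. In the disjoint union of the open segments $[r]$, $r\in\mathcal R$, let $U(\mathcal R,W)$ be the set of points that have no occurrence in $W$ and none in $\mathcal R$ other than the tautological one. This set is relatively closed. Write $\mathrm m$ for Lebesgue measure. The appendix shows that
$$\mathrm m\big(U(\mathcal R,\emptyset)\big)\ge(1-2d)\,\#\mathcal R.\tag{1}$$

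Let $Z\subset U(\mathcal R,\emptyset)$ be measurable. Distinct occurrences in $x$ of points of $Z$ land at distinct points. Only countably many $g$ are involved, since $g$ is determined by a rational interval of $[x]$, contained in $g[r]$, around a landing point. Therefore the set of landing points has measure
$$\int_Z\#\{\text{occurrences of }p\text{ in }x\}\,dp\le|x|.\tag{2}$$

The elements $x$ for which this integral vanishes form a convex subgroup $H_Z$. It contains $N$. Indeed, an arc of $[r]$ that lies in a block is covered by finitely many translates of either of its halves, so it contains only finitely many points of $Z$.

**Lemma 7.** *Let $Z\subset U(\{r\},\emptyset)$ have positive measure, and let $y_1,\dots,y_k\in H$. There is $Z'\subset Z$ of positive measure such that $\langle H_{Z'},r\rangle=H_{Z'}*\langle r\rangle$ and this group contains every $y_i$. The retraction $\theta$ onto $H_{Z'}$ that kills $r$ satisfies*
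$$\theta(y_i)\in\operatorname{cv}(y_i,r),\qquad\sum|\theta(y_i)|\le\big(1+1/\mathrm m(Z)\big)\sum|y_i| .$$

*Proof.* By (2), the points of $Z$ with at most $\sum|y_i|/\mathrm m(Z)$ occurrences in the $y_i$ altogether form a set of positive measure. There are countably many possible ordered lists of occurrences, so the list is constant on some subset $Z'$ of positive measure.

Let $g_1,\dots,g_s$ be the occurrences in $y=y_i$, in order, and consider the finite tree $D=[y]\cup\bigcup_jg_j[r]$. For all but finitely many $p\in Z'$, the points $g_jp$ have valence two in $D$ and are the only places where $p$ occurs in $D$. They cut $D$ into $s+1$ components in a row, and $g_j[r]$ joins the $j$th component to the next. Travel from $o$ to $yo$, making the $j$th crossing along the whole of $g_j[r]$. This writes
$$y=x_0r^{\pm1}x_1\cdots r^{\pm1}x_s,\qquad x_j\in H_{Z'}\cap\operatorname{cv}(y,r),\qquad\sum|x_j|\le|y|+s .$$

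It remains to prove that the product is free. Suppose that a word of this form, with $s\ge1$ and $x_j\in H_{Z'}$, equals $1$. It traces a closed path in a finite tree. For almost every $p\in Z'$, each factor $r^{\pm1}$ crosses one translate of $p$, these points have valence two, and no other factor crosses them. A closed path in a tree must cross one of them twice in succession, in opposite directions. The two occurrences land at the same point, so they coincide. Hence the word contains $r^{\pm1}\cdot1\cdot r^{\mp1}$. $\square$

### 4.2 Good lifts

**Definition 4.** A finite set $W\subset H$ *covers* $\mathcal R$ if $U(\mathcal R,W)$ is null. It is *good* if it covers no non-empty $\mathcal R$.

By (1) and (2), a set covered by $W$ has at most $\sum_{x\in W}|x|/(1-2d)$ elements. A union of two covered sets is covered. So $W$ covers a largest finite set of relators. Every finite subset of $K$ is good.

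**Lemma 8.** *Let $W$ be good.*

1. *The map $\pi$ is injective on $\langle W\rangle$.*
2. *If $y\in\langle\operatorname{cv}(W),N\rangle$, then $W\cup\{y\}$ is good.*
3. *For every tuple $\bar y$ in $H$ there is a tuple $\bar y'$ with $\pi(\bar y')=\pi(\bar y)$ such that $W\cup\bar y'$ is good. If $W=\emptyset$, the total length of $\bar y'$ is bounded in terms of $d$ and the total length of $\bar y$.*

*Proof.* 1. Let $a\in\langle W\rangle$ with $\pi(a)=1$. Take a smallest set $\mathcal R$ whose normal closure in $H$ contains $a$, and suppose it is non-empty. For some $r\in\mathcal R$, the part $Z$ of $U(\mathcal R,W)$ on $[r]$ has positive measure. Apply Lemma 7 to the conjugators in an expression for $a$. The retraction $\theta$ kills $r$, and it fixes $a$ and the other relators of $\mathcal R$. This contradicts minimality. So $a=1$.

2. For $Z=U(\mathcal R,W)$, the group $H_Z$ contains $W$ and $N$, hence $y$. So $U(\mathcal R,W\cup\{y\})$ has the same measure as $Z$.

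3. Let $\mathcal R$ be the largest set covered by $W\cup\bar y$. Since $W$ is good, we can list it as $r_1,\dots,r_m$, choosing the last element first, so that the part $Z_i$ of $U(\{r_1,\dots,r_i\},W)$ on $[r_i]$ has positive measure. If $W=\emptyset$, then (1) allows $\mathrm m(Z_i)\ge1-2d$.

Apply the retractions of Lemma 7 to $\bar y$ for $r_m,r_{m-1},\dots,r_1$ in turn. The result $\bar y'$ has the same image in $G$, lies in $\operatorname{cv}(\bar y\cup\mathcal R)$, and satisfies the length bound. It lies in every $H_{Z_i'}$, because $r_1,\dots,r_{i-1}\in H_{Z_i'}$.

Suppose that $W\cup\bar y'$ covers $\mathcal S$. Let $Z$ be the part of $U(\mathcal S\cup\mathcal R,W\cup\bar y)$ on the relators outside $\mathcal R$. The group $H_Z$ contains $\bar y$ and $\mathcal R$, hence $\bar y'$. So almost every point of $Z$ lies in $U(\mathcal S,W\cup\bar y')$, and $Z$ is null. Thus $W\cup\bar y$ covers $\mathcal S\cup\mathcal R$, which gives $\mathcal S\subset\mathcal R$.

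If $r_i$ were the last element of $\mathcal S$, almost all of $Z_i'$ would lie in the null set $U(\mathcal S,W\cup\bar y')$. So $\mathcal S$ is empty. $\square$

### 4.3 Proof of Theorem 1

For every good tuple $a$ and every formula $\phi$,
$$H\models\phi(a)\iff G_\delta\models\phi(\pi(a)).\tag{3}$$
This follows by induction on $\phi$. The atomic case is Lemma 8(1). A witness in $G_\delta$ has a lift that keeps the tuple good, by Lemma 8(3). A witness in $H$ can be chosen to keep the tuple good, by Proposition 2 and Lemma 8(2).

Theorem 3 for ${}^*F$ gives $H\prec{}^*F$. The basis of $F$ is a good tuple. So, by (3), $G_\delta$ and $F$ satisfy the same sentences with constants.

Next we check $(*)$ for $G$. Let $x_1,x_2,w$ be as in $(*)$. By Lemma 8(3), the four elements $x_i$, $w^{-1}x_iw$ have a good lift of length at most $M_1\ell$, where $M_1$ is standard and depends only on $M$ and $d$. Extend it to a good tuple by a lift of $w$. By Lemma 8(1), the two conjugacy relations hold in ${}^*F$. Apply the free group case of $(*)$, with $M_1\ell$ in place of $M$, and project to $G$.

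Thus $G$ is admissible, and Theorem 3 gives $G_\delta\prec G$. Every sentence true in $F$ is therefore true in $G$, which contradicts the choice of $G$. So every sentence true in $F$ is almost surely true in $\Gamma$. The converse follows by taking negations. $\square$

**Remark.** Theorem 1 compares $\Gamma$ with $F_n$. The rank is immaterial by [Se2, KM], and the argument above also shows this. It uses only the conclusions of Theorem A and inequality (1). Both hold, with $d=0$, for the small cancellation presentation $\langle e_1,\dots,e_{n+1}\mid e_{n+1}^{-1}w\rangle$ of $F_n$, where $w$ is a long random word in $e_1,\dots,e_n$. Hence $F_{n+1}\equiv F_n$.

## 5 Appendix: The role of the density

Apart from Theorem A, randomness enters only through the next lemma. Given some relators, call a subword of one of them *repeated* if it, or its inverse, can be read at another position in these relators.

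**Lemma 9.** *Fix $m$, $s$ and $\varepsilon>0$. Almost surely, in any $m$ distinct relators, any $s$ repeated subwords together cover at most $(2d+\varepsilon)m\ell$ letters.*

*Proof.* Fix the positions of the subwords and of their repetitions. The number of choices is polynomial in $\ell$. Join two letter positions when a repetition matches them. Every covered position is joined to a different one. So, if more than $(2d+\varepsilon)m\ell$ positions are covered, then more than $(d+\varepsilon/2)m\ell$ positions are not first in their connected component.

Reveal the letters in order. At each such position the letter is prescribed by an earlier one, and it takes the prescribed value with conditional probability at most $1/(2n-1)$. There are at most $(2n-1)^{dm\ell}$ choices of relators. The total probability is therefore at most a polynomial in $\ell$ times $(2n-1)^{-\varepsilon m\ell/2}$. $\square$

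If the relators are required to be cyclically reduced, this estimate changes only by a constant factor.

To deduce (1), let $\mathcal R=\{r_1,\dots,r_m\}$. The complement of $U(\mathcal R,\emptyset)$ is the union of the interiors of the arcs $[r_i]\cap g[r_j]$ with $(g,j)\ne(1,i)$. If its measure exceeded $2dm$, finitely many of these arcs would cover more than $(2d+\varepsilon)m$ for some standard $\varepsilon>0$. Each arc comes from an intersection of two segments in the Cayley tree of ${}^*F$. The action on that tree is free, so the intersection is a repeated subword. This contradicts Lemma 9.
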